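# Unit L-functions of correspondences and a conjecture of Deligne

Claude

*Autonomous unpublished manuscript*

Let $p$ be a prime, $k$ an algebraic closure of $\mathbb F_p$, and $X$ a quasi-projective $k$-scheme defined over $\mathbb F_p$, with Frobenius endomorphism $\mathrm{Fr}$. Let $c=(c_1,c_2):C\to X\times X$ be a correspondence with $c_1$ proper and $c_2$ quasi-finite, and put $c^{(r)}=(\mathrm{Fr}^r c_1,c_2)$. A cohomological correspondence $u$ over $c^{(r)}$, on a constructible $\mathbb Z_p$-sheaf $\mathcal L$, acts on $R\Gamma_c(X,\mathcal L)$. It also acts on the stalks along each periodic orbit, and the Euler product over these orbits is a power series $L(c^{(r)},u)\in 1+T\mathbb Z_p[[T]]$.

When $c$ is the identity, $r=1$ and $u$ is Frobenius, this is the usual $L$-function. In that case Katz [12] conjectured, and Emerton and Kisin [9] proved, that étale cohomology accounts for all its zeros and poles in the closed unit disc. We prove this for every correspondence.

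**Theorem.** *There is an integer $r(c)$, independent of $\mathcal L$ and $u$, such that for $r\ge r(c)$ the series*
$$L(c^{(r)},u)\cdot\det\bigl(1-Tu\mid R\Gamma_c(X,\mathcal L)\bigr)$$
*converges and has no zero on the disc $|T|\le 1$.*

The ring $\mathbb Z_p$ may be replaced by any complete noetherian local ring with finite residue field of characteristic $p$. The main theorem of [9] is the case of the identity correspondence; see (1.6). As an application we obtain Deligne's conjecture on the trace formula at the prime $p$.

**Theorem.** *Let $\Lambda$ be a finite local $\mathbb Z_p$-algebra, let $\mathcal L\in D^b_{ctf}(X,\Lambda)$ carry a Frobenius structure $\phi$, and let $u$ be a cohomological correspondence on $\mathcal L$ over $c$. For all large $r$, the trace of $u\phi^r$ on $R\Gamma_c(X,\mathcal L)$ is the sum of its traces on the stalks at the fixed points of $c^{(r)}$.*

For $\ell$-adic sheaves with $\ell\ne p$, this conjecture was proved by Fujiwara [10], and in a sharper form by Varshavsky [15]. At $p$, Deligne [7] treated the Frobenius correspondence with reduced coefficients of characteristic $p$. Witte [17] extended the theorem of [9] to noncommutative coefficients, again for Frobenius. The only result for other correspondences that we know is Takata's [13]. It assumes that $c_2$ is étale, and requires either an automorphism of finite order, or smooth compactifications subject to further conditions. For $\mathbb Z/p^n$ with $n>1$ these include liftability and freeness of the cohomology.

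The disc in the first theorem cannot be enlarged, even for Frobenius, by Wan's examples [16]. We do fall short of the $\ell$-adic theory in two respects. Our proof needs $X$ to be quasi-projective rather than merely separated, and our explicit bound for $r(c)$ is cruder than the ramification bound of [15].

As in [9], we pass to coherent sheaves, lift the coefficients to characteristic zero, and compute traces. The use of Frobenius to make a correspondence contracting comes from [10] and [15], and a coherent fixed point formula is also used in [13]. The new difficulty is that a correspondence need not preserve any stratification, so one cannot reduce to a lisse sheaf. Instead we enlarge the correspondence to a complete intersection, on which the obstructions to a global coherent model vanish.

Section 1 states the results, and Section 2 constructs the complete intersection. Section 3 builds the coherent model. Section 4 proves the main theorem, apart from a residue calculation which occupies Section 5. Section 6 deduces Deligne's conjecture.

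## 1. Notation and statement of results

**(1.1)** Let $W$ be the ring of Witt vectors of $k$, with Frobenius $\sigma$. Unless we say otherwise, $\Lambda$ is a finite commutative local ring with maximal ideal $\mathfrak m$ and residue field $\mathbb F$ of characteristic $p$, and $\mathfrak m^n=0$. Determinants and traces on a perfect complex are alternating products and sums over the terms of a strictly perfect representative. They depend only on the class of the endomorphism in the derived category.

**(1.2)** A *correspondence* will always have $c_1$ proper and $c_2$ quasi-finite, so that $c$ is finite. An *operator* over $c$ on $\mathcal L\in D^b_{ctf}(X,\Lambda)$ is a morphism $u:c_{2!}c_1^{-1}\mathcal L\to\mathcal L$. Composing with pull-back along $c_1$ gives an endomorphism $u$ of $R\Gamma_c(X,\mathcal L)$.

Regard $z\in C(k)$ as an edge from $x=c_1z$ to $y=c_2z$. It gives a map $u_z:\mathcal L_x\to\mathcal L_y$, and so a path $\gamma$ gives a map $u_\gamma$. A *prime cycle* is a closed path, taken up to rotation, which is not a repetition of a shorter one. If there are finitely many closed paths of each length, we put
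$$L(c,u)=\prod_{\gamma\text{ prime}}\det(1-T^{|\gamma|}u_\gamma)^{-1},\qquad Q(c,u)=L(c,u)\det(1-Tu\mid R\Gamma_c(X,\mathcal L)).$$

Amitsur's formula [1] expresses $\det(1-T\sum_z u_z)$ as a product over primitive cyclic words in the $u_z$. It shows that, modulo any power of $T$, the series $L(c,u)^{-1}$ equals this determinant on $\bigoplus_{x\in S}\mathcal L_x$ for a large finite set $S$. Hence $L$ and $Q$ do not change if we push $u$ forward along a finite morphism $C\to C'$ of such correspondences.

**(1.3)** Let $\mathbb P=\mathbb P^N_W$ have coordinates $x=(x',x'')$, where $x'=(x_0,\dots,x_a)$ and $a<N$. Put $Z=\{x'=0\}$ and $Y=\mathbb P\setminus Z$. Fix a closed embedding $X\subset Y_k$ defined over $\mathbb F_p$. To obtain one, take for $x'$ forms of one degree cutting out the boundary in a projective closure of $X$, and for $x''$ all monomials of that degree.

A *hull of degree $\alpha\geq1$* for $c$ consists of forms $f_1,\dots,f_N\in W[x,y]$ of bidegree $(\alpha,\alpha)$ such that:

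- (a) they vanish on $c(C)$;
- (b) the forms $f_i(x;0,y'')$ involve only $x'$ and $y''$, and have no common zero on $\mathbb P^a\times Z$;
- (c) their zero scheme in $Y\times Y$ is quasi-finite over the second factor.

Every correspondence has a hull, by Lemma 2.1. We call $c^{(r)}$ *admissible* if $c$ has a hull of degree $\alpha$ with $p^r>\alpha^N$. Finite disjoint unions of such twists, possibly with different $r$, are also called admissible.

**Theorem 1.4.** *Let $c$ be admissible. Then $c$ has finitely many closed paths of each length, and for every operator $u$ over $c$ on an object of $D^b_{ctf}(X,\Lambda)$,*
$$Q(c,u)\in 1+\mathfrak mT\Lambda[T].$$

Passing to the limit gives the following statement, which contains the first theorem of the introduction.

**Corollary 1.5.** *Let $\Lambda$ be a complete noetherian local ring with finite residue field of characteristic $p$, and let $c$ be admissible. For a compatible system of objects of $D^b_{ctf}(X,\Lambda/\mathfrak m^n)$ with operators $u$, we have $Q(c,u)\in1+\mathfrak mT\Lambda\langle T\rangle$, where $\Lambda\langle T\rangle$ is the $\mathfrak m$-adic completion of $\Lambda[T]$.*

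**(1.6)** If $X$ is affine, take $a=0$. The forms $x_0y_i-x_iy_0$ are a hull of degree $1$ for the identity, so $(\mathrm{Fr},\mathrm{id})$ is admissible. Its prime cycles are the closed points of the $\mathbb F_p$-scheme underlying $X$. Theorem 1.4 therefore gives [9, Theorem 1.5] for affine schemes over $\mathbb F_p$. The general case of that theorem follows by stratification, as in [9, §2 and (4.4)].

## 2. Preliminaries on correspondences

**Lemma 2.1.** *Every correspondence on $X$ has a hull.*

*Proof.* Let $C^+$ be the closure of $c(C)$ in $\mathbb P_k\times\mathbb P_k$, and let $B=\mathbb P\times Z$. Since $c_1$ is proper, $C^+\cap(Y\times\mathbb P)=c(C)$, so $C^+\cap B\subset Z\times Z$. As $\mathbb P^a\times Z$ has relative dimension $N-1$, there are forms $g_1,\dots,g_N$ of bidegree $(1,1)$ in $(x',y'')$ with no common zero on it.

For large $\alpha$, each $g_i^\alpha$ vanishes on the scheme $C^+\cap B$. By Serre vanishing there are forms $f_i$ over $k$, of bidegree $(\alpha,\alpha)$, which vanish on $C^+$ and restrict to $g_i^\alpha$ on $B$. They form an affine space. Increasing $\alpha$, we may assume that its members take arbitrary values at any $N+1$ points outside $C^+\cup B$.

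Fix $y\in Y(k)$, and suppose the $f_i$ have infinitely many common zeros in $(\mathbb P\times y)\setminus C^+$. Then some $f_i$ vanishes on a positive-dimensional component of the zero set of $f_1,\dots,f_{i-1}$ there. This condition has codimension at least $N+1$. Since $\dim Y_k=N$, a general tuple avoids it for all $y$. As $c_2$ is quasi-finite, (c) then holds in the special fibre.

The same count with $C^+$ empty shows that, in the generic fibre, (c) holds for a general tuple restricting to $(g_i^\alpha)$ on $B$. The lifts of our tuple with this restriction are Zariski dense, so one of them is a hull. ∎

**(2.2)** We write the proof of Theorem 1.4 for a single twist $c^{(r)}$. For a disjoint union, one replaces the schemes $\mathcal C,\tilde{\mathcal C}$ below by disjoint unions and the complexes $\Omega,\tilde\Omega,\mathcal W,\Theta_j$ by direct sums, and uses common constants. Nothing else changes.

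Put $q=p^r$ and $e=\alpha^N$, so that $e<q$. Let $h_i(x,y)=f_i^{\sigma^r}(x,y^q)$, and let $\mathcal C\subset Y\times Y$ be defined by $h_1^n,\dots,h_N^n$. From now on $c_1,c_2$ denote the projections of $\mathcal C$. By (b), $c_1$ is proper. By (c), $c_2$ is a flat, quasi-finite local complete intersection; let $\omega$ be its relative dualizing sheaf.

The twist $c^{(r)}$ maps $C_{\rm red}$ to $\mathcal C_k$. By (1.2) and part (i) of the next lemma, we may replace $X$ by $Y_k$ and $C$ by $\mathcal C_k$.

For each $x\in Y(k)$ choose a lift in $Y(W)$, and let $\mathfrak p_x$ be its ideal. Let $\pi:\tilde Y\to\mathbb P$ be the blow-up of $Z$, with exceptional divisor $D$. Let $D_1,D_2$ be the two pull-backs of $D$ to $\tilde Y\times\tilde Y$, and let $\tilde{\mathcal C}$ be the schematic closure of $\mathcal C$ there.

**Lemma 2.3.**

*(i) For each $W$-algebra $R$ of finite length there is an $s_0$ such that $\mathfrak p_x^s\subset\mathfrak p_y^{s+1}$ in the local ring of $\mathcal C_R$ at every edge $(x,y)$, for all $s\ge s_0$. There are finitely many closed paths of each length.*

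*(ii) For every point $\zeta$ of $\mathcal C_k$ we have $\kappa(c_1\zeta)\subset(\kappa(c_2\zeta)^{\rm sep})^p$.*

*(iii) For large $b$, the divisor $bD_1-(b+1)D_2$ restricts to an effective Cartier divisor on $\tilde{\mathcal C}$ with support $\tilde{\mathcal C}\setminus\mathcal C$.*

*Proof.* By Bézout's theorem, the fibres in (c) have length at most $e$.

(i) It follows that $\mathfrak p_x^e\subset\mathfrak p_y^q+(p,h_1,\dots,h_N)$. The last ideal is nilpotent on $\mathcal C_R$. So $\mathfrak p_x^{ej}\subset\mathfrak p_y^{q(j-\nu)}$ for a fixed $\nu$ and all large $j$, and we conclude because $e<q$. On the scheme of closed paths of length $m$ we get $\mathfrak p_x^s\subset\mathfrak p_x^{s+m}$ at each vertex, so its points are isolated.

(ii) If $\zeta=(x,y)$, then $x$ has degree at most $e<q$ over $k(y)^q$. Its inseparable degree divides $q/p$, so $k(x)^{q/p}\subset(k(y)^{\rm sep})^q$.

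(iii) Let $t_1,t_2$ be local equations of $D_1,D_2$. Condition (b) gives $t_1^\alpha\in(t_2^q,h_1,\dots,h_N)$. The $h_i$ are nilpotent on $\tilde{\mathcal C}$ and $\alpha<q$. So $t_1^{b-1}\in(t_2^{b+1})$ there for large $b$. Hence $t_1^b/t_2^{b+1}$ is regular, is divisible by $t_1$, and vanishes exactly on the boundary. ∎

**(2.4)** On $\mathbb P\times\mathbb P$, with projections $p_1,p_2$, put
$$\Omega=\mathcal Hom\bigl(\mathrm{Kos}(h_1^n,\dots,h_N^n),\,p_1^*\omega_{\mathbb P}\bigr)[N],$$
where Kos is the Koszul complex. Define $\tilde\Omega$ on $\tilde Y\times\tilde Y$ by the same formula. Both restrict to $\omega$ on $Y\times Y$, and there is a natural map $\tilde\Omega\to p_1^*\omega_{\tilde Y}[N]$.

Extend $\omega$ to a coherent sheaf $\mathcal W$ on $\tilde{\mathcal C}$. After twisting $\mathcal W$ by a negative multiple of $D_1+D_2$, the identity of $\omega$ extends to a map $\mathcal W\to\tilde\Omega$. Fix $b$ as in Lemma 2.3(iii), and put
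$$\Theta_j=R(\pi\times\pi)_*\,\mathcal W\bigl(jbD_1-j(b+1)D_2\bigr).$$
If $\iota:Y\times Y\to\mathbb P\times\mathbb P$ is the inclusion, that lemma gives $\varinjlim\Theta_j=R\iota_*\omega$.

Let $I$ be the ideal of $Z$. The complex $R\pi_*\mathcal O(-sD)=I^s$ is perfect, of Tor-amplitude in $[-N,0]$. By duality for $\pi$, the map $\mathcal W\to\tilde\Omega$ induces maps
$$\Theta_j\longrightarrow\Omega\otimes p_1^*(I^{jb})^\vee\otimes p_2^*I^{jb}\tag{2.5}$$
which are the identity over $Y\times Y$. All these objects are defined over $W$, and we use their derived base changes to any $W$-algebra.

## 3. Étale sheaves and coherent models

**(3.1)** Put $A=\Lambda\otimes_{\mathbb Z_p}W$. This is a finite product of artinian local rings, and $\bar A=A/\mathfrak mA$ is a product of copies of $k$. A bar denotes derived reduction modulo $\mathfrak m$. Functors on complexes are derived.

Étale locally on source and target, $c_2$ is finite flat. So on étale sheaves of $\mathcal O$-modules, the exact functor $c_{2!}$ has the exact right adjoint $c_2^!=\omega\otimes c_2^*$, with the trace as counit.

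For a $W$-algebra $R$, let $\mathcal K_R$ be the stable $\infty$-category of quasi-coherent complexes $M$ on $Y_R$ equipped with an *operator* $U:c_1^*M\to c_2^!M$. The complex of maps from $M$ to $M'$ is the fibre of the map
$$R\mathrm{Hom}(M,M')\to R\mathrm{Hom}(c_1^*M,c_2^!M')$$
which measures the failure to commute with $U$. As $c_1^*$ is right $t$-exact and $c_2^!$ is $t$-exact, truncations and cohomology sheaves inherit operators.

Let $\mathcal E$ be the analogous category of complexes of étale $A$-modules on $Y_k$ with an operator as in (1.2). The trace gives a functor $\mathcal K_A\to\mathcal E$. In particular an edge $z=(x,y)$ gives a map $U_z$ between étale stalks of $M$.

Following the usage of [5], we call a sheaf in $\mathcal K_R$ *nil* if each coherent subsheaf lies in the last term of a chain of coherent subsheaves $0=G_0\subset\dots\subset G_m$ with $U(c_1^*G_i)\subset c_2^!G_{i-1}$. Nil sheaves are closed under subquotients and extensions. A *nil-isomorphism* is a map whose cone has nil cohomology sheaves. Reduction modulo $\mathfrak m$ preserves nil-isomorphisms between bounded complexes.

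For a complex $\Theta$ on $\mathbb P\times\mathbb P$, put
$$\mathrm{Op}_\Theta(P,P')=R\mathrm{Hom}(p_1^*P,\Theta\otimes p_2^*P').$$
Let $\mathcal K_R(\Theta)$ be the category of perfect complexes $P$ on $\mathbb P_R$ with an operator in $\mathrm{Op}_\Theta(P,P)$. An operator for $\Theta=R\iota_*\omega$ is the same as an operator on $P|_Y$.

**(3.2)** A *standard bundle* is a finite sum of copies of $\mathcal O(-1),\dots,\mathcal O(-N-1)$. A *standard complex* is a bounded complex of these. By Beilinson's theorem [2], every perfect complex on $\mathbb P_A$ or $\mathbb P_{\bar A}$ is represented by a standard complex, and there are no higher Ext groups between standard bundles. Over $\bar A$, a complex with cohomology in degrees $[i,i']$ has a standard representative in degrees $[i-N,i'+N]$.

The next lemma is the reason for passing to a hull.

**Lemma 3.3.**

*(i) For standard bundles $E,E'$ over any $W$-algebra, $\mathrm{Op}_\Omega(E,E')$ lies in degrees $\le0$.*

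*(ii) If $P',P''\in\mathcal K_{\bar A}(\Omega)$ are standard, in degrees $\ge-d$ and $<-d$ respectively, then $\mathrm{Hom}(P',P''[1])=0$.*

*(iii) If $P\in\mathcal K_A(\Omega)$ is standard, its stupid truncation triangles lift to $\mathcal K_A(\Omega)$. Moreover, any triangle $\bar P'\to\bar P\to\bar P''$ in $\mathcal K_{\bar A}(\Omega)$ with outer terms as in (ii) is the reduction of such a triangle, for a suitable standard representative of $P$.*

*Proof.* (i) Take $E=\mathcal O(-v)$ and $E'=\mathcal O(-v')$, with $1\le v,v'\le N+1$. We are computing the hypercohomology of a complex whose term in degree $i-N$, for $0\le i\le N$, is a sum of copies of
$$\mathcal O(v-N-1+in\alpha,\ -v'+in\alpha q).$$
For $i\ge1$ both twists are at least $-N$, so there is no higher cohomology. For $i=0$ the first twist is at least $-N$, so the cohomology lies in degrees $\le N$.

(ii) Both $R\mathrm{Hom}_{\mathbb P}(P',P'')$ and $\mathrm{Op}_\Omega(P',P'')$ lie in degrees $\le-1$. The fibre therefore lies in degrees $\le0$.

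(iii) Let $P'\to P\to P''$ be a stupid truncation triangle. To lift it is to choose a null-homotopy of the element of $\mathrm{Op}_\Omega(P',P'')$ induced by $U$. This complex lies in degrees $\le-1$. So null-homotopies exist, and their classes form a torsor under $H^{-1}$. Being the top cohomology group, $H^{-1}$ surjects onto its analogue over $\bar A$.

It remains to lift the underlying triangle of complexes. The given triangle is the stupid truncation of a standard representative of $\bar P$. That representative is the sum of a contractible complex and the reduction of a minimal representative of $P$, and both summands lift. ∎

**(3.4)** We use the Riemann–Hilbert functor of Bhatt and Lurie [3, §§6–10]. For a $k$-scheme $S$, it is an exact functor $\mathrm{RH}$ from étale $\mathbb Z/p^n$-sheaves to quasi-coherent $W_n(\mathcal O_S^{\rm perf})$-modules with a bijective Frobenius $F$. (For $n>1$ one glues the affine case, treated in [3, §9].) It has the following properties:

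- On the étale site, $\mathcal G$ is the kernel of $1-F$ on $\mathrm{RH}(\mathcal G)$.
- It commutes with finite direct image, and takes inverse image to extension of scalars.
- It sends a locally constant $\mathbb F_p$-sheaf $\mathcal G$ to $\mathcal G\otimes\mathcal O^{\rm perf}_S$.

Teichmüller lifts of the coordinates give a map $\mathcal O_Y\to W_n(\mathcal O^{\rm perf}_{Y_k})$. The analogous map from $\mathcal O_{Y\times Y}$ to $W_n(\mathcal O_{\mathcal C_k}^{\rm perf})$ sends $h_i$ to a multiple of $p$, so it kills $h_i^n$. Thus RH takes $\Lambda$-sheaves on $Y_k$ and $\mathcal C_k$ to quasi-coherent sheaves on $Y_A$ and $\mathcal C_A$.

Let $\mathcal G$ be a $\Lambda$-sheaf with an operator $u$. Factoring $c_2$ as an open immersion followed by a finite map, we get $\mathcal O$-linear maps of étale sheaves
$$c_{2!}c_1^*\mathrm{RH}(\mathcal G)\to c_{2!}\mathrm{RH}(c_1^{-1}\mathcal G)\to\mathrm{RH}(c_{2!}c_1^{-1}\mathcal G)\xrightarrow{u}\mathrm{RH}(\mathcal G).$$
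These define an operator $U$ which commutes with $F$ and extends $u$.

Now represent $\mathcal L$ by a complex of injectives, so that $u$ is a chain map. Truncate this complex and apply the construction termwise. We obtain $M=\mathrm{RH}(\mathcal L)\in\mathcal K_A$ and a map $\mathcal L\otimes W\to M$ in $\mathcal E$. By exactness, $\bar M=\mathrm{RH}(\bar{\mathcal L})$.

**Lemma 3.5.** *Let $\mathcal H$ be a constructible sheaf of $\mathbb F$-vector spaces on $Y_k$ with an operator. Then $\mathrm{RH}(\mathcal H)$ is a union of coherent subsheaves $K_0\subset K_1\subset\cdots$, containing $\mathcal H$, such that $FK_{j+1}=K_j$ and $U(c_1^*K_{j+1})\subset c_2^!K_j$.*

*Proof.* Choose a stratification by smooth strata $S$ on which $\mathcal H$ is locally constant. Let $K_j$ consist of the sections whose restriction to each $S$ lies in $\mathcal H\otimes\mathcal O_S^{1/p^j}$. These subsheaves are quasi-coherent and exhaustive, and $FK_{j+1}=K_j$. Since the strata are normal, an equivalent condition is that the value at each geometric point $\bar\eta$ over $\eta\in Y_k$ lies in
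$$\mathcal H_{\bar\eta}\otimes_{\mathbb F_p}(\kappa(\eta)^{\rm sep})^{1/p^j}.$$

Embed $\mathcal H$ in a finite sum of sheaves $g_*\mathbb F_p$, with $g:V\to Y_k$ finite and $V$ normal and integral. The condition at the generic point of $V$ shows that $K_j$ maps into $g_*\mathcal O_V^{1/p^j}$. So $K_j$ is coherent.

Let $v$ be a section of $K_{j+1}$ and $\lambda$ a function on $\mathcal C_k$, both étale-local. The value of $U_z(\lambda v)$ at $\bar\eta$ is a sum of terms $\lambda(\bar\zeta)\,u_{\bar\zeta}\bigl(v(c_1\bar\zeta)\bigr)$, with $c_2\bar\zeta=\bar\eta$. By Lemma 2.3(ii), each term satisfies the condition defining $K_j$. ∎

**Proposition 3.6.** *There are an object $P\in\mathcal K_A(\Omega)$ and a factorization $\mathcal L\otimes W\to P|_Y\to M$, with the first map in $\mathcal E$ and the second in $\mathcal K_A$, such that $\bar P|_Y\to\bar M$ is a nil-isomorphism.*

*Proof.* **Step 1: a coherent model.** We claim that $M$ is the colimit of a uniformly bounded sequence of coherent complexes $M_j\in\mathcal K_A$, with each $M_j\to M$ a nil-isomorphism. Lemma 3.5 gives this for $\mathrm{RH}(\mathcal H)$.

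The property is stable under extensions. Indeed, maps out of a bounded coherent object commute with uniformly bounded sequential colimits. So a connecting map $M''\to M'[1]$ lifts to a map between suitably reindexed sequences, and we take fibres. The claim follows by filtering $\mathcal L$ by its truncations, and its cohomology sheaves by powers of $\mathfrak m$.

Objects of $D^b_{ctf}(Y_k,\Lambda)$ are compact [4, §6.4], hence retracts of finite complexes of sheaves $g_!\Lambda$ with $g$ étale and with affine source. Applying this to $\mathcal L$ and $c_{2!}c_1^{-1}\mathcal L$, we see that $\mathcal L\otimes W\to M$ factors in $\mathcal E$ through some $M_j$. We also see that, for large $d$,
$$\mathrm{Hom}_{\mathcal E}(\mathcal L\otimes W,\mathcal G)=0\quad\text{for all }\mathcal G\text{ in degrees}<-d.\tag{3.7}$$
Choose $d_1$ so that $\bar M$ lies in degrees $\ge-d_1$. Choose $d>d_1+2N$ satisfying (3.7), and put $d_2=d+N+1$.

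**Step 2: a perfect approximation.** Write $A$ as a quotient of a polynomial ring $S$ over $W$, and let $i:Y_A\to Y_S$ be the immersion. For bounded coherent $G\in\mathcal K_A$, the counit $i^*i_*G\to G$ is a map in $\mathcal K_A$, because $\mathcal C$ is defined over $W$. Its source is perfect since $Y_S$ is regular, and it is surjective on top cohomology.

Iterating on the cones, we obtain $P_1\to M_j$ with $P_1$ perfect and with cone in degrees $<-d_2$. By (3.7), the map from $\mathcal L\otimes W$ lifts to $P_1$. The cone of $\bar P_1\to\bar M$ has nil cohomology in degrees $\ge-d_2$. Hence
$$H^i(\bar P_1)\text{ is nil for }-d_2<i<-d_1.$$

Add to $P_1$ a copy of $P_1[1]$, with zero operator and zero map to $M$. The nil statements are unaffected, and $P_1$ now extends to a perfect complex on $\mathbb P_A$ [14, 5.2.2]. We denote the extension by $P_1$ also.

**Step 3: extending the operator.** Filter $\bar P_1$ by its truncations, and refine the filtration by extending subsheaves from $Y$. We obtain a finite filtration on $\mathbb P_{\bar A}$ which over $Y$ is a filtration in $\mathcal K_{\bar A}$. Its graded pieces are $\tau_{\le-d_2}\bar P_1$, $\tau_{\ge-d_1}\bar P_1$, and pieces with zero operator over $Y$. All the pieces are perfect.

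The operator on $P_1$, its compatibility with the filtration, and the null-homotopies on the intermediate pieces are a finite amount of data. As $R\iota_*\omega=\varinjlim\Theta_j$, they descend to some $\Theta_j$. By (2.5), tensoring with $I^{jb}$ carries them into $\mathcal K_A(\Omega)$ and $\mathcal K_{\bar A}(\Omega)$ without changing anything over $Y$. Call the resulting object $P_2$.

**Step 4: removing the low degrees.** Define two classes of objects of $\mathcal K_{\bar A}(\Omega)$:

- $\mathcal S^+$: those with a standard representative in degrees $\ge-d$, and with nil cohomology on $Y$ in degrees $<-d_1$;
- $\mathcal S^-$: those with a standard representative in degrees $<-d$, and with nil cohomology on $Y$ in degrees $>-d_2$.

Both classes are closed under extensions. Consider the objects $G$ which fit in a triangle $G^+\to G\to G^-$ with $G^\pm\in\mathcal S^\pm$. By Lemma 3.3(ii), every triangle $G^-\to G\to G^+$ splits. The octahedral axiom then shows that these objects are closed under extensions; this is the usual gluing of weight decompositions [6].

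Each graded piece of $\bar P_2$ is such an object. By (3.2) and the choice of $d$ and $d_2$, the top piece lies in $\mathcal S^+$ and the bottom piece in $\mathcal S^-$. For a piece with zero operator we use its stupid truncation. So $\bar P_2$ has such a triangle, and Lemma 3.3(iii) lifts it to a triangle $P\to P_2\to P''$ over $A$.

By (3.7), the map from $\mathcal L\otimes W$ lifts to $P|_Y$. The cone of $\bar P|_Y\to\bar M$ has nil cohomology in degrees $>-d_2$, because $\bar P''\in\mathcal S^-$. In a degree $i\le-d_2$ its cohomology is $H^{i+1}(\bar P)|_Y$, which is nil because $\bar P\in\mathcal S^+$. ∎

## 4. Proof of Theorem 1.4

**(4.1)** Let $P\in\mathcal K_R(\Omega)$, with $R$ of finite length over $W$, and write $P/\mathfrak p_x^s$ for the derived tensor product with $\mathcal O/\mathfrak p_x^s$. By Lemma 2.3(i), for $s\ge s_0$ an edge $z=(x,y)$ induces a map
$$U_z:P/\mathfrak p_x^s\to P/\mathfrak p_y^{s+1}.$$
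So a closed path $\gamma$ at $x$ gives an endomorphism $U_\gamma$ of $P/\mathfrak p_x^s$. Since $\det(1-Tfg)=\det(1-Tgf)$, its determinant is independent of $s\geq s_0$ and of the base point. We put
$$L(P)=\prod_{\gamma\text{ prime}}\det(1-T^{|\gamma|}U_\gamma)^{-1}.$$

For the global side, factor $\Omega\to R\iota_*\omega$ through some $\Theta_{j_0}$ over $W$. For $j\ge j_0$ the operator gives a map on $\tilde Y\times\tilde Y$,
$$p_1^*\bigl(\pi^*P(-jbD)\bigr)\to\mathcal W\otimes p_2^*\bigl(\pi^*P(-j(b+1)D)\bigr).$$
Composing with $\mathcal W\to\tilde\Omega\to p_1^*\omega_{\tilde Y}[N]$ and integrating along $p_2$, we get an endomorphism $U$ of the perfect complex
$$G_j(P)=R\Gamma(\tilde Y,\pi^*P(-jbD)).$$
For $j\ge b$ it is a composite $G_j\to G_{j+1}\to G_j$, and the composite in the other order is the endomorphism of $G_{j+1}$. Hence
$$\Delta(P)=\det(1-TU\mid G_j(P))$$
is independent of $j\ge\max(j_0,b)$.

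The system $G_j(P)$ is Deligne's coherent cohomology with compact support [11, Appendix]. By transitivity of trace maps, $U$ acts on it as pull-back along $c_1$, followed by the operator and the trace along $c_2$. The action on étale cohomology has the same description. So extension by zero gives a map $R\Gamma_c(Y_{k,\text{ét}},P)\to G_j(P)$ which commutes with $U$.

The following exact formula is proved in Section 5.

**Proposition 4.2.** *For every $P\in\mathcal K_A(\Omega)$ we have $L(P)\Delta(P)=1$.*

**(4.3)** Now let $P$ be given by Proposition 3.6. We compare $L(P)$ and $\Delta(P)$ with their étale counterparts, using two observations.

First, a map of perfect complexes which commutes with endomorphisms up to a chosen homotopy gives a triangular endomorphism of its cone. The determinant on the cone is the ratio of the two determinants.

Second, on a minimal complex over $A$, reduction modulo $\mathfrak m$ is the same as passing to the cohomology of the reduction. So an endomorphism which is nilpotent on that cohomology has determinant in the group $1+\mathfrak mTA[T]$.

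Fix a degree $i$, and put $\mathcal H=H^i(\bar{\mathcal L})$ and $\mathcal N=H^i(\bar P)|_Y$. The map $\mathcal N\to\mathrm{RH}(\mathcal H)$ lands in one of the lattices $K=K_j$ of Lemma 3.5, with $j\ge1$. Thus we have maps
$$\mathcal H\otimes k\to\mathcal N\to K,$$
compatible with the operators, and the second has nil kernel and cokernel.

**Lemma 4.4.** *We have $L(c,u)/L(P)\in1+\mathfrak mTA[T]$.*

*Proof.* Fix $s\ge s_0$, and let $J_x$ be the cone of $\mathcal L_x\otimes W\to P/\mathfrak p_x^s$. Each edge $(x,y)$ gives a map $J_x\to J_y$.

The map $\mathcal H_x\otimes k\to H^i(\bar P/\mathfrak p_x^s)$ is injective, since evaluation of $\bar M$ at $x$ gives a retraction. So $H^i(\bar J_x)$ is its cokernel. We claim that there is an $m_1$ such that every path of length $m_1$ acts as zero on these cokernels.

We use the uniform Artin–Rees theorem [8]. It says that for coherent sheaves $G'\subset G$ on a $k$-variety there is an $l$ with
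$$G'\cap\mathfrak p_x^{s+l}G\subset\mathfrak p_x^sG'$$
for all closed points $x$ and all $s$. Choose $l$ to work for the images of the differentials of $\bar P$, and for the image of $\mathcal N$ in $K$.

Follow a class in $H^i(\bar P/\mathfrak p^s)$ along a path, omitting the varying point from the notation. After $l$ edges it lifts to $H^i(\bar P/\mathfrak p^{s+l})$. By the choice of $l$, it then comes from an element $v$ of the étale stalk of $\mathcal N$.

Each $U_z$ commutes with $F$ and maps $K$ into $FK$. So after $m$ more edges the image of $v$ lies in $F^mK$. The spaces $K/\mathfrak p^{s+l}K$ have bounded dimension. Once $m$ exceeds this bound, the image of $F^m$ on such a space is spanned by $F$-fixed vectors. These come from $\mathcal H$, because the perfection of the space is $\mathcal H_x\otimes k$. By the choice of $l$, we now have
$$v\in\mathcal H\otimes k+\mathfrak p^s\mathcal N+\ker(\mathcal N\to K).$$
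A bounded number of further edges kills the last summand and preserves the other two. Since $\mathfrak p^s\mathcal N$ maps to zero in $H^i(\bar P/\mathfrak p^s)$, the claim follows. Only finitely many $i$ occur, so one $m_1$ works for all of them.

Replace each $J_x$ by a minimal complex. Paths of length $m_1$ act by matrices with entries in $\mathfrak mA$, so paths of length $nm_1$ act by zero. Therefore $\det(1-T^{|\gamma|}U_\gamma\mid J_x)$ lies in $1+\mathfrak mTA[T]$ for every cycle $\gamma$, and equals $1$ if $|\gamma|\ge nm_1$. Only finitely many prime cycles are shorter than this. ∎

**Lemma 4.5.** *We have $\det(1-Tu\mid R\Gamma_c(Y_k,\mathcal L))/\Delta(P)\in1+\mathfrak mTA[T]$.*

*Proof.* Call $\bigcap_m\mathrm{im}\,U^m$ the *stable part* of a vector space with an endomorphism $U$. By (4.3), it suffices to show that
$$H^*_c(Y_k,\bar{\mathcal L})\otimes k\to H^*(G_j(\bar P))$$
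is bijective on stable parts.

For a bounded coherent $G\in\mathcal K_{\bar A}$, let $\hat H^*_c(G)$ be the inverse limit of Deligne's cohomology groups. Extending $G$ to $\mathbb P_{\bar A}$ and its operator to some $\Theta_j$, we can apply the construction of (4.1). It shows that the stable part of $\hat H^*_c(G)$ equals that of the finite-dimensional space $H^*(G_j(G))$ for large $j$. These stable parts therefore have long exact sequences, and they vanish for nil sheaves.

By truncation, the five lemma and (4.3), we are reduced to the map $H^*_c(Y_k,\mathcal H)\otimes k\to\hat H_c^*(K)$.

Choose a coherent extension $\tilde K$ of $K$ to $\tilde Y$ with no sections supported on $D$. For large $s$, $F$ maps $\tilde K(-sD)$ into $\tilde K(-(s+1)D)$. So $1-F$ is surjective on the étale sheaf $\tilde K(-sD)$, and its kernel is the extension by zero of $\mathcal H$. The Artin–Schreier sequence, as in [7], identifies
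$$H^*_c(Y_k,\mathcal H)\otimes k=\bigcap_mF^m\hat H^*_c(K).$$

On $\hat H_c^*(K)$ the operator $U$ commutes with $F$, since pull-back along $c_1$ and the map $c_{2!}c_1^*K\to K$ both do. By Lemma 3.5, $U$ factors through $\hat H_c^*(FK)$, so $\mathrm{im}\,U\subset\mathrm{im}\,F$. Hence $\mathrm{im}\,U^m\subset\mathrm{im}\,F^m$ for all $m$. The stable part of $\hat H_c^*(K)$ thus lies in $H^*_c(Y_k,\mathcal H)\otimes k$, and so equals the stable part of that space. ∎

**(4.6)** Proposition 4.2 and Lemmas 4.4 and 4.5 show that $Q(c,u)\in1+\mathfrak mTA[T]$. This series has coefficients in $\Lambda$, and $\Lambda\to A$ is faithfully flat. Theorem 1.4 follows. ∎

## 5. Proof of Proposition 4.2

**(5.1)** Both $L$ and $\Delta$ are multiplicative in triangles of $\mathcal K_A(\Omega)$. By Lemma 3.3(iii), we may assume that $P=E$ is a standard bundle.

Write $A$ as a quotient of a finite flat $W$-algebra $A'$. By Lemma 3.3(i), $U$ lifts to $A'$. Then $\Delta(E)$ is defined over $A'$, and so is $L(E)$, as the limit of the series over the rings $A'/p^t$.

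As $A'$ is torsion-free, it suffices to compare logarithmic derivatives. So we must prove, over $R=A'/p^t$ and for each $m\ge1$, that
$$\mathrm{Tr}(U^m\mid G_j(E))=\sum_\gamma\mathrm{Tr}(U_\gamma\mid E/\mathfrak p_x^s).\tag{5.2}$$
Here $\gamma$ runs over the closed paths of length $m$ with a base point $x$. We may take $j$ as large as we like.

**(5.3)** Put $E_j=\pi^*E(-jbD)$. The endomorphism $U$ of $G_j(E)$ is given by a kernel
$$\kappa\in H^N\bigl(\tilde Y\times\tilde Y,\ p_1^*(E_j^\vee\otimes\omega_{\tilde Y})\otimes p_2^*E_j\bigr).$$
By the Künneth formula and Serre duality, $\mathrm{Tr}(U^m)$ is the integral over $\tilde Y^m$ of the trace of $p_{m,1}^*\kappa\cdots p_{2,3}^*\kappa\cdot p_{1,2}^*\kappa$.

By (4.1), $\kappa$ lifts to $\tilde\Omega$ and takes values in $E_j(-jD)$. So the class being integrated comes from
$$H^0\bigl(\tilde Y^m,\tilde\Omega_m(-j\partial)\bigr),\qquad\text{where }\tilde\Omega_m=\bigotimes_{i\bmod m}p_{i,i+1}^*\tilde\Omega$$
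and $\partial$ is the divisor $\tilde Y^m\setminus Y^m$.

The perfect complex $\tilde\Omega_m$ does not depend on $j$. It is supported on the union of $\partial$ and the finite set of closed paths, and it splits accordingly. The summand supported on $\partial$ is killed by a power of the equation of $\partial$. For large $j$ it therefore contributes nothing. The integral is thus a sum of Grothendieck residues, one for each closed path.

**(5.4)** Fix a closed path $\gamma$. Choose an $N$-tuple of formal coordinates $\xi_i$ at its $i$th vertex, generating $\mathfrak p$, and let $\xi_{m+1}$ be a second copy of $\xi_1$. Let $H_i$ be the $N$-tuple of equations $h^n(\xi_i,\xi_{i+1})$. Near the $i$th edge, the operator has the form
$$v\mapsto\mathrm{Res}\begin{bmatrix}g_iv\,d\xi_i\\ H_i\end{bmatrix}$$
for a matrix $g_i(\xi_i,\xi_{i+1})$. Put $g=g_m\cdots g_1$. The contribution of $\gamma$ in (5.3) is $\rho(1)$, where
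$$\rho(\tau)=\mathrm{Res}\begin{bmatrix}\mathrm{tr}(g)\,d\xi_1\cdots d\xi_{m+1}\\ H_1,\dots,H_m,\ \xi_{m+1}-\tau\xi_1\end{bmatrix}.$$

In the quotient of $R[\tau][[\xi_1,\dots,\xi_{m+1}]]$ by the denominators, Lemma 2.3(i) gives
$$(\xi_1)^s\subset(\xi_2)^{s+1}\subset\dots\subset(\xi_{m+1})^{s+m}\subset(\xi_1)^{s+m}.$$
By Nakayama's lemma all the coordinates are nilpotent there. So the quotient is finite over $R[\tau]$, and $\rho$ is a polynomial in $\tau$ whose formation commutes with specialization.

Write $\xi=\xi_1$ and $\eta=\xi_{m+1}$. Modulo $\tau^J$ we have, in each coordinate,
$$\eta^J=(\eta-\tau\xi)\sum_{0\le\beta<J}\tau^\beta\xi^\beta\eta^{J-1-\beta}.$$
Apply the transformation law for residues, and then transitivity [11, III.9]. Letting $J$ grow, we obtain
$$\rho(\tau)=\sum_{\beta\in\mathbb N^N}\tau^{|\beta|}\cdot\bigl(\text{coefficient of }\eta^\beta\text{ in }\mathrm{tr}\,U_\gamma(\xi^\beta)\bigr).$$
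The terms with $|\beta|\ge s$ vanish, by Lemma 2.3(i). Hence $\rho(1)=\mathrm{Tr}(U_\gamma\mid E/\mathfrak p_x^s)$.

The conventions for ordering differentials could affect this calculation only by a sign depending on $N$ and $m$. The same calculation applies to the graph of a constant map of $\mathbb P^N$, acting on $\mathcal O$. There both sides of (5.2) equal $1$, so the sign is $+$. This proves (5.2), and with it Proposition 4.2. ∎

## 6. Deligne's conjecture for $p$-power torsion sheaves

**(6.1)** Let $c:C\to X\times X$ be any correspondence as in (1.2), and let $u$ be an operator over $c$ on $\mathcal L\in D^b_{ctf}(X,\Lambda)$. Let $\phi:\mathrm{Fr}^{-1}\mathcal L\to\mathcal L$ be a morphism, for example the Frobenius structure of a complex defined over $\mathbb F_p$. Then $u\phi^r$ is an operator over $c^{(r)}$. For large $r$ the fixed point set is finite, and we put
$$\delta_r=\sum_{z\in\mathrm{Fix}(c^{(r)})}\mathrm{Tr}\bigl((u\phi^r)_z\bigr)-\mathrm{Tr}\bigl(u\phi^r\mid R\Gamma_c(X,\mathcal L)\bigr).$$

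**Theorem 6.2.** *We have $\delta_r=0$ for all large $r$. If $\Lambda$ is a field, the trace formula holds for every operator over every admissible twist $c^{(r)}$.*

*Proof.* If $\Lambda$ is a field, Theorem 1.4 gives $Q=1$. The coefficient of $T$ in this identity is the trace formula.

In general, choose $r_0$ so that $\mathrm{id}^{(r_0)}$ and all $c^{(r)}$ with $r\ge r_0$ are admissible. Fix $0\le i<r_0$. Over the ring $\Lambda[\epsilon]/(\epsilon^2)$, consider the admissible correspondence
$$c'=\mathrm{id}^{(r_0)}\sqcup c^{(r_0+i)},$$
with the operator $u'$ equal to $\phi^{r_0}$ on the first part and $\epsilon\,u\phi^{r_0+i}$ on the second.

Prime cycles with no edge in $C$ give the Euler product of $\phi^{r_0}$. Those with at least two edges in $C$ contribute $1$. Those of length $m$ with exactly one edge in $C$ correspond to the fixed points $z$ of $c^{(mr_0+i)}$, and each contributes $1+\epsilon T^m\mathrm{Tr}((u\phi^{mr_0+i})_z)$. Expanding the determinant on cohomology to first order in $\epsilon$ as well, we find
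$$\frac{Q(c',u')}{Q(\mathrm{id}^{(r_0)},\phi^{r_0})}=1+\epsilon\sum_{m\ge1}\delta_{mr_0+i}\,T^m.$$
By Theorem 1.4 the left side is a polynomial. So $\delta_{mr_0+i}=0$ for large $m$, for each of the finitely many $i$. ∎

**(6.3)** For complete $\Lambda$ as in Corollary 1.5, it follows that $\delta_r\to0$ in the $\mathfrak m$-adic topology. In contrast with Theorem 1.4, the bound on $r$ in Theorem 6.2 must depend on the coefficients. For the constant sheaf $\mathbb Z/p^n$ on $\mathbb A^1$ and the identity correspondence, one has $\delta_r=p^r$.
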